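\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\ze}{\zeta}
\newcommand{\eps}{\varepsilon}
\newcommand{\ti}{\tilde}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[On the mKdV Equation with Rough Non-Decaying Initial Data]{On the Cauchy Problem for the
modified Korteweg--de Vries Equation with Rough Non-Decaying Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

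\keywords{mKdV, non-decaying data, steplike, finite-gap background, Weyl function}
\subjclass[2020]{Primary 35Q53, 37K15; Secondary 34B20, 34L40}

\begin{abstract}
We construct global solutions of the defocusing modified Korteweg--de Vries equation, as unique
limits of smooth solutions, for initial data in a weighted space which contains $L^p(\R)$ for
$1\le p<\infty$, $H^s(\R)$ for $s>-1/2$, and all uniformly local Sobolev spaces of positive order.
Steplike finite-gap asymptotics are shown to persist without any condition on derivatives or
moments of the perturbation. The weight is optimal.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real solutions of the modified Korteweg--de Vries (mKdV) equation
\beq\label{mKdV}
v_t=-v_{xxx}+6v^2v_x,\qquad v(x,0)=v_0(x),
\eeq
whose initial data are neither smooth nor decaying. Egorova and Teschl \cite{ET} obtained a global
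classical solution when $v_0$ approaches two quasi-periodic, finite-gap potentials $u_\pm$ so fast that
\beq\label{hypoET}
\pm\int_0^{\pm\infty}\Big|\frac{d^n}{dx^n}\big(v_0(x)-u_\pm(x)\big)\Big|(1+|x|^{m_0})\,dx<\infty,
\qquad 0\le n\le n_0+1,
\eeq
with $m_0\ge8$ and $n_0\ge m_0+5$. This takes at least eight moments and fourteen derivatives.
We will see that the single condition with $n=m_0=0$ already determines a global solution with the
asymptotics of $u_\pm$. In fact, no background is needed. Let $X$ be the Banach space
of real distributions $v_0=f+g+W'$, with $f\in H^1_\loc$, $g\in L^2_\loc$, and $W\in C_0(\R)$, for which
\beq\label{normX}
\Big\|\frac{f'}{1+|x|}\Big\|_2+\Big\|\frac{f}{\sqrt{1+|x|}}\Big\|_4
+\Big\|\frac{g}{\sqrt{1+|x|}}\Big\|_2+\|W\|_\infty+\|W\|_{H^{1/4}}
\eeq
is finite. The norm is the infimum of \eqref{normX} over all decompositions.

To describe a large subspace of $X$, let $\mathcal U$ be the set of uniformly locally square
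integrable functions $u$ with
\[
\int_0^1\omega(h)^2\frac{dh}{h}<\infty,\qquad
\omega(h)=\sup_{|y|\le h}\,\sup_{x\in\R}\|u(\cdot+y)-u\|_{L^2(x,x+1)}.
\]
It contains the uniformly local Sobolev spaces $H^s_{\rm ul}$ for all $s>0$, and so all bounded
H\"older continuous functions. Let $\mathcal K$ be the linear span of $\mathcal U$, the spaces
$L^p(\R)$ with $1\le p<\infty$, and the spaces $H^s(\R)$ with $s>-1/2$. Then $\mathcal K\subset X$, and
$C_c^\infty(\R)$ is dense in $X$ (Lemma~\ref{lemX}).

For decaying data, Harrop-Griffiths, Killip, and Vi\c san \cite{HKV} proved global well-posedness in
$H^s(\R)$, $s>-1/2$; see also \cite{HKVZ}. Periodic $L^2$ data were treated by Kappeler and Topalov \cite{KT}.
The results we know for other asymptotics ask for considerably more regularity. They cover smooth
symbols \cite{KPST}, $H^s$ perturbations with $s>1/2$ of smooth backgrounds, locally in time \cite{Pa},
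and certain reflectionless almost periodic data \cite{LL}. Closest in scope is the work of Kotani, Wang,
Xu, and Zhang \cite{KWXZ}. They construct the flows of the nonlinear Schr\"odinger hierarchy up to order $N$
for all data with $2N+1$ bounded derivatives, which means seven derivatives for the flow \eqref{mKdV}.
For the KdV equation see \cite{La1}, \cite{La2} ($H^{-1}(\R)$ perturbations of smooth backgrounds),
\cite{GRR} (singular steplike data), and \cite{Wa} (smooth bounded data).

We now state the results. Schwartz data have unique global Schwartz solutions \cite{Ka}, \cite{Ts},
and as in \cite{HKV}, \cite{KT} rough solutions are understood as limits of these. A solution $u$ is
\emph{classical} if $u,u_x,u_{xx},u_{xxx},u_t$ are continuous. It is a \emph{bounded classical solution}
if in addition $u,u_x,u_{xx}$ are bounded on each strip $|t|\le T$.

\begin{theorem}\label{main}
Let $v_0\in X$.
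\begin{enumerate}[\rm(i)]
\item There is a unique
\[
v\in C(\R,H^{-1}_\loc(\R))\cap L^2_\loc(\R^2)
\]
such that $v_n\to v$ in both spaces whenever $v_n$ are Schwartz solutions with $v_n(\cdot,0)\to v_0$
in $X$. It depends continuously on $v_0\in X$. The cubes $v_n^3$ converge to a distribution on $\R^2$
determined by $v_0$, and with this meaning of $v^3$ we have $v_t=-v_{xxx}+2(v^3)_x$ and $v(\cdot,0)=v_0$.
\item Any bounded classical solution with initial datum $v_0$ coincides with $v$.
\item Let $v_0\in\mathcal K$, and let $u_\pm$ be bounded classical solutions such that
$v_0(\cdot+y)-u_\pm(\cdot+y,0)\to0$ in the sense of distributions as $y\to\pm\infty$. Then, for every $T>0$,
\beq\label{asym}
\lim_{y\to\pm\infty}\Big(\sup_{|t|\le T}\|(v-u_\pm)(\cdot,t)\|_{H^{-1}(y,y+1)}
+\int_{-T}^T\!\int_y^{y+1}|v-u_\pm|^2dx\,dt\Big)=0.
\eeq
\end{enumerate}
\end{theorem}

For finite-gap backgrounds this gives the following.

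\begin{corollary}\label{cor}
Let $u_\pm(x,t)$ be any two real, quasi-periodic, finite-gap solutions, and suppose that for some $p\in[1,\infty)$
\[
\pm\int_0^{\pm\infty}|v_0(x)-u_\pm(x,0)|^p\,dx<\infty.
\]
Then \eqref{mKdV} has a unique global solution in the sense of Theorem~\ref{main}, and it satisfies
\eqref{asym}. The same holds after adding to $v_0$ any element of $H^s(\R)$, $s>-1/2$.
\end{corollary}

Under the hypotheses of \cite{ET} our solution is the classical one found there. For general data we
do not claim a rate in \eqref{asym}, local integrability of $v^3$, or that $v(\cdot,t)\in X$.
Theorem~\ref{thmspec} characterizes $v$ spectrally, without reference to approximations.

The weight in \eqref{normX} cannot be improved, even if one asks only for convergence of the solutions as distributions in $x$.

\begin{theorem}\label{sharp}
Let $\varphi\in C_c^\infty(0,\infty)$ and $\vartheta\in C_c^\infty(1,2)$ be real and nonzero. Let $u$ and $v_N$,
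$N\in\mathbb N$, be the solutions with initial data $\varphi(x)$ and $\varphi(x)+\vartheta(x/N^2)\cos(Nx)$.
Then, for almost every $t\in(1,2)$, $v_N(\cdot,t)$ does not converge to $u(\cdot,t)$ in the sense of distributions.
\end{theorem}

These data would converge to $\varphi$ if $(1+|x|)^{-1}$ were replaced by a weight which is $o(|x|^{-1})$,
either in the terms of \eqref{normX} containing $f$ or in the term containing $g$. They are also uniformly
bounded and equal to $\varphi$ for $x<N^2$. So a bound in $L^\infty$, unlike a bound in $H^s_{\rm ul}$ with $s>0$,
does not make the influence of distant data small.

The proof does not use the Marchenko equation. The Lax system carries the Weyl functions at one point of
the $(x,t)$ plane to those at another by an entire matrix. A maximum principle for these matrices shows
that what happens near the origin at frequency $R$ is controlled by the initial datum on $|x|\lesssim R^2$.
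This gives compactness, and an ordering property of the same matrices identifies the limit.

\section{The Lax system}

We first collect some facts about the Lax system; see \cite{AKNS}, \cite{FT} for scattering theory and
\cite{Re1} for Weyl theory. For a classical solution, \eqref{mKdV} is the compatibility condition of
\beq\label{Lax}
\psi_x=\begin{pmatrix}v&k\\-k&-v\end{pmatrix}\psi,\qquad
\psi_t=\begin{pmatrix}V_1&k(V_2+2v_x)\\-k(V_2-2v_x)&-V_1\end{pmatrix}\psi,
\eeq
where $V_1=4k^2v+2v^3-v_{xx}$ and $V_2=4k^2+2v^2$. We write
\[
P=(x,t),\quad O=(0,0),\quad \Theta(P,k)=kx+4k^3t,\quad \Pi(k)=\frac{1+|k|^2}{|\im k|},\quad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]
Let $\Phi(P,k)$ be the fundamental matrix of \eqref{Lax} with $\Phi(O,k)=\mathbb I$. It is entire of order
at most three, is real for real $k$, and has determinant one. Moreover $\Phi(P,0)=\diag(e^w,e^{-w})$, where
\beq\label{defw}
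w_x=v,\qquad w_t=2v^3-v_{xx},\qquad w(O)=0.
\eeq
The matrix $Y(P,k)=\Phi(P,0)^{-1}\Phi(P,k)$ satisfies $Y(P,0)=\mathbb I$ and
\beq\label{canon}
Y_x=k\begin{pmatrix}0&e^{-2w}\\-e^{2w}&0\end{pmatrix}Y.
\eeq

The Hamiltonian $\diag(e^{2w},e^{-2w})$ of this canonical system has trace at least $2$, so both ends are in
the limit point case. Thus for $k\in\C_+$ the first equation in \eqref{Lax} has a Weyl solution which is square
integrable near $\pm\infty$. It is a multiple of $e_\pm=(1,\pm m_\pm)^T$, where $m_\pm=m_\pm(P,k)$ are Herglotz
functions of $k$. The Weyl matrix $M$, defined by
\beq\label{defM}
M+\frac J2=-\frac{e_+e_-^T}{m_++m_-}=\frac1{m_++m_-}\begin{pmatrix}-1&m_-\\-m_+&m_+m_-\end{pmatrix},
\eeq
is symmetric, with $\im M\ge0$ and $\det M=-1/4$.

We write $M[u]$ for the Weyl matrix of a potential $u$ at $x=0$. By \eqref{canon} it is defined whenever $u$ has a
continuous primitive, which we normalize to vanish at $0$. If such primitives converge locally uniformly, then
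the transfer matrices converge, and by the nesting of Weyl discs so do the Weyl matrices. This applies in
particular to convergence in $X$.

For the Weyl solution $\psi$ at $+\infty$ put
\[
\alpha=\psi_1-i\psi_2,\qquad s=\frac{\psi_1+i\psi_2}{\alpha},\qquad
E=\im(\overline{\psi_1}\psi_2)=\im k\int_x^\infty|\psi|^2dy.
\]
Then
\beq\label{alg}
|\psi|^2\le|\alpha|^2\le2|\psi|^2,\qquad 4E=|\alpha|^2(1-|s|^2),
\eeq
\beq\label{ric}
\alpha_x/\alpha=ik+vs,\qquad s_x=-2iks+v(1-s^2).
\eeq
Since $|\psi|^2\ge2E$, the function $Ee^{2x\im k}$ is nonincreasing in $x$. For $k=i\ka$, $\ka>0$, we may take
$\psi_1$ real and $\psi_2$ imaginary. Hence $m_+=ie^{-\ze}$ with a real function $\ze=\ze(P,\ka)$, and \eqref{Lax} gives
\beq\label{zeta}
v=\tfrac12\ze_x-\ka\sinh\ze,\qquad (\log E)_x=-2\ka\cosh\ze.
\eeq

If $v$ is a Schwartz solution, we take for $\psi$ the Jost solution, which solves both equations in \eqref{Lax}.
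It is analytic in $\C_+$ and continuous in $\overline{\C_+}$, and $e^{-i\Theta}\psi\to(1,i)^T$ both as $x\to+\infty$ and as
$k\to\infty$ in $\overline{\C_+}$. There is a similar solution at $-\infty$. The next identity is a form of the
microscopic conservation laws used in \cite{KV}, \cite{HKV} to prove local smoothing.

\begin{lemma}
For a Schwartz solution, the function
\[
G(P,\ka)=\frac1{2\ka}\log\frac{E(O,i\ka)}{E(P,i\ka)}-x+4\ka^2t
\]
satisfies $G_x=\cosh\ze-1$ and
\beq\label{cons}
G_t+G_{xxx}=\tfrac32\ze_x^2\cosh\ze+2\ka^2(\cosh\ze-1)^2(\cosh\ze+2).
\eeq
\end{lemma}

\begin{proof}
The first claim follows from \eqref{zeta}. As $E=-i\psi_1\psi_2$, the second equation in \eqref{Lax} gives
$G_t=(2v^2-4\ka^2)\cosh\ze-2v_x\sinh\ze+4\ka^2$. Eliminating $v$ by \eqref{zeta} we obtain
\[
G_t=\tfrac12\ze_x^2\cosh\ze-\ze_{xx}\sinh\ze+2\ka^2(\cosh^3\ze-3\cosh\ze+2).
\]
Now add $G_{xxx}=\ze_x^2\cosh\ze+\ze_{xx}\sinh\ze$.
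\end{proof}

\section{Toda maps}

In this section a Weyl matrix is any symmetric $2\times2$ matrix function $M$, analytic in $\C_+$, with $\im M\ge0$ and
$\det M=-1/4$. We extend it by $M(\bar k)=\overline{M(k)}$. It has a Herglotz representation
\[
M(k)=B_0+B_1k+\int_\R\frac{1+\la k}{\la-k}\,d\si(\la)
\]
with real symmetric $B_0$, $B_1\ge0$, and $\si\ge0$. In particular $\|M(k)\|\le C\|M(i)\|\Pi(k)$. The matrix $M+J/2$ has
rank one, and its norm is at least $1/2$ because its antisymmetric part is $J/2$.

Following Remling \cite{Re2}, we call an entire matrix function $Z$ a \emph{Toda map} from $M$ to another Weyl matrix $\ti M$ if
$Z$ is real on $\R$, $\det Z=1$, and $\ti M=ZMZ^T$. Since $ZJZ^T=J$, it maps the range of $M\pm J/2$ to that of $\ti M\pm J/2$.
Its \emph{gain} is
\[
\gamma_Z(k)=\frac{\|Z(M+J/2)\|}{\|M+J/2\|},\qquad k\in\C_+,
\]
the factor by which it stretches the range of $M+J/2$. Gains multiply under composition. We say that $Z$ has \emph{type} $(x,t)$
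if it is of finite order and
\[
\log\gamma_Z(k)=-\im(kx+4k^3t)+o(|k|)\quad\text{along every ray }\arg k\in(0,\pi).
\]
Constant matrices in $SL(2,\R)$ have type $(0,0)$. If \eqref{Lax} carries Weyl solutions to Weyl solutions, as it does for
Schwartz solutions, then by \eqref{defM} the matrix $\Phi(P,\cdot)$ is a Toda map from the Weyl matrix at $O$ to that at $P$.

\begin{lemma}\label{lemsplit}
Let $Z$ be a Toda map from $M$ to $\ti M$. Then
\[
Z(M+J/2)=F+\Gamma,\qquad \Gamma(k)=\int_\R\frac{1+\la k}{\la-k}\,Z(\la)\,d\si(\la),
\]
where $F$ is entire and real on $\R$. With $C$ depending only on a bound for $\|M(i)\|$ and $\|\ti M(i)\|$, we have for
$k\in\C_+$ and $0<\eps\le1$
\beq\label{estF}
\|F\|\le C\Pi\,(1+\gamma_Z),\qquad \|Z\|\le C\Pi\,(\gamma_Z+\gamma_Z^{-1}),
\eeq
\beq\label{kolm}
\int_\R\|\Gamma(\la+i\eps)\|^{1/2}\frac{d\la}{1+\la^2}\le C.
\eeq
\end{lemma}

\begin{proof}
Stieltjes inversion gives $d\ti\si=Z\,d\si\,Z^T$. Therefore
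\beq\label{big}
\begin{pmatrix}d\si&d\si\,Z^T\\Z\,d\si&d\ti\si\end{pmatrix}\ge0,
\eeq
and the entries of $Z\,d\si$ have total variation at most $C$. So $\Gamma$ is well defined and $\|\Gamma\|\le C\Pi$. Since
$(Z(k)-Z(\la))/(\la-k)$ is entire, $ZM-\Gamma$ continues analytically across every bounded interval. This gives $F$ and its
bound. The bound for $Z$ follows from
\[
ZJ=Z(M+J/2)-\big(Z^{-1}(\ti M+J/2)\big)^T.
\]
Each entry of $\Gamma$ is a difference of two Herglotz functions $m$ with $|m(i)|\le C$. The harmonic function
$\re\sqrt{-im}$ majorizes $|m/2|^{1/2}$, and its Poisson representation gives \eqref{kolm}, as in Kolmogorov's theorem.
\end{proof}

For a Toda map with $Z(0)=\mathbb I$ set
\[
\xi^+(Z)=-Z_{21}'(0),\qquad \xi^-(Z)=Z_{12}'(0).
\]
Note that \eqref{canon} implies $\pa_x\xi^\pm(Y)=e^{\pm2w}$. The next lemma is in the spirit of de Branges' ordering theorem
\cite{dB}. Its use of the Phragm\'en--Lindel\"of principle is modelled on Bennewitz's proof of the local Borg--Marchenko
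theorem \cite{Be}.

\begin{lemma}\label{lemorder}
Let $Z_1,Z_2$ be Toda maps starting from the same Weyl matrix, of types $(x_1,t)$ and $(x_2,t)$, with
$Z_1(0)=Z_2(0)=\mathbb I$. If $x_1<x_2$, then $\xi^\pm(Z_1)\le\xi^\pm(Z_2)$.
\end{lemma}

\begin{proof}
The matrix $Z=Z_2Z_1^{-1}$ is a Toda map of finite order, say from $M$ to $\ti M$, and its gain tends to zero along every ray.
So $K=Z(M+J/2)$ is $o(|k|)$ along nonreal rays. The same holds for $\Gamma$ by dominated convergence, and hence for $F$.

We have $\|F\|\le C\Pi(1+\|Z\|)$, and $\log\Pi$ is locally integrable. The mean value inequality for the subharmonic function
$\log^+\|F\|$ therefore shows that $F$ has finite order. By the Phragm\'en--Lindel\"of principle in narrow sectors,
$(F(k)-F(0))/k$ is bounded, and so it vanishes. Thus $K$ differs from $\Gamma$ by a real constant. In view of \eqref{big},
\[
\mathcal M=\begin{pmatrix}M&K^T\\K&\ti M\end{pmatrix}
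\]
is then a matrix Herglotz function.

Let $e\in\R^2$ and $\hat e=(-Z^Te,e)\in\C^4$. Then $\mathcal M\hat e=-\frac12(JZ^Te,Je)$, and at $k=i\eps$ we find
\[
0\le\im(\hat e^*\mathcal M\hat e)=\tfrac12\im\big((Z^Te)^*JZ^Te\big)=-\eps\,e^TZ'(0)Je+O(\eps^2).
\]
The two coordinate vectors give $\xi^\pm(Z)\ge0$. Finally, $Z'(0)=Z_2'(0)-Z_1'(0)$.
\end{proof}

\section{The initial data and their transfer matrices}

Fix $0\le\rho\in C_c^\infty(-1,1)$ with integral one, and let $\rho_h(x)=h^{-1}\rho(x/h)$.

\begin{lemma}\label{lemX}
$C_c^\infty(\R)$ is dense in $X$. Every $u\in\mathcal K$ lies in $X$, and its translates form a relatively compact subset of $X$.
\end{lemma}

\begin{proof}
For density, cut off and mollify each of $f$, $g$, $W$. When $f$ is cut off at $|x|\sim n$, the derivative of the cutoff
contributes $n^{-4}\int_{|x|\sim n}f^2=O(n^{-5/2})$ to the square of the first term in \eqref{normX}.

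For $2\le p<\infty$ the space $L^p$ embeds in $X$ by H\"older's inequality, with $f=W=0$. For $u\in L^1$ or $u\in H^s$,
$s>-1/2$, write $u=u*\rho+(u*\tau)'$ with $\tau(x)=1_{(0,\infty)}(x)-\int_{-\infty}^x\rho$. The function $\tau$ is bounded and
compactly supported, and its Fourier transform is $O(|\la|^{-1})$. Hence $u*\rho\in L^2$ and $u*\tau\in C_0\cap H^{1/4}$, with bounds.
For $1<p<2$ use $L^p\subset L^1+L^2$. All these spaces have translation invariant norms and contain $C_c^\infty$ densely. The
translates of a test function tend to zero in $X$ at infinity, so relative compactness follows.

Let $u\in\mathcal U$. Take a smooth dyadic partition of unity $\theta_j$, $j\ge0$, with $\theta_j$ supported where $1+|x|\sim2^j$. Put
$h_j=2^{-j/4}$, $f_j=\theta_j\,(u*\rho_{h_j})$, and $g_j=\theta_ju-f_j$. Then
\[
\int\frac{g_j^2\,dx}{1+|x|}\le C\omega(h_j)^2,\qquad
\int\frac{f_j'^2+f_j^4}{(1+|x|)^2}\,dx\le C2^{-j}h_j^{-2}=C2^{-j/2}.
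\]
Both bounds are summable, and the supports have bounded overlap. So $\sum_{j>n}\theta_ju\to0$ in $X$, uniformly over the
translates of $u$. For fixed $n$ the remaining parts are relatively compact in $L^2$ by the Kolmogorov--Riesz theorem.
\end{proof}

Next we estimate transfer matrices in a dyadic range of real $k$. The device of subtracting the values of the transmission
coefficient at two imaginary points is taken from \cite{KVZ}. Here no smallness of $f$ or $g$ is available.

\begin{lemma}\label{lemtrace}
There are absolute constants $c_0,C>0$ with the following property. Let $f,W\in H^1(\R)$ and $g\in L^2(\R)$ be supported in
a compact interval, with $\|W\|_\infty\le c_0$. Let $\Psi(k)$ be the transfer matrix of $f+g+W'$ across this interval. For $R>0$ put
\[
q=\|g\|_2^2+R^{-2}\big(\|f'\|_2^2+\|f\|_4^4\big)+R^2\|W\|_2^2.
\]
Then
\[
\int_{R\le|\la|\le2R}\log\|\Psi\|\,d\la\le C(R+q),\qquad
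\int_{|\la|\le2R}\log\|\Psi\|\,d\la\le C(R+q+\|f\|_2^2).
\]
\end{lemma}

\begin{proof}
Let $\psi=e^{ikx}(1,i)^T$ to the right of the interval. To its left we have $\alpha=2a(k)e^{ikx}$ with $a$ entire. The function
$A=\log|a|$ is bounded on $\overline{\C_+}$ by \eqref{ric}. It is nonnegative by \eqref{alg} and the monotonicity of $Ee^{2x\im k}$.
For real $\la$ the matrix $\Psi(\la)$ is unitarily equivalent to an element of $SU(1,1)$ whose diagonal entries have modulus $|a(\la)|$.
So $\log\|\Psi(\la)\|\le A(\la)+\log2$. The Poisson formula and \eqref{zeta} give
\beq\label{trace}
\frac2\pi\int_\R\frac{\ka^2A(\la)}{\ka^2+\la^2}\,d\la=2\ka A(i\ka)=2\ka^2\int_\R(\cosh\ze-1)\,dx.
\eeq

Let $\ka\in\{R,2R\}$, and set
\[
\eta=\ze-2W\in H^1(\R),\qquad \ti g=\ka(\sinh\ze-\sinh\eta),\qquad d=\ka\|\cosh\ze-1\|_2.
\]
Then $\frac12\eta'-\ka\sinh\ze=f+g$. We square and integrate, using $\int\eta'\sinh\eta=0$, and obtain
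\beq\label{defect}
\|f+g\|_2^2-2\ka A(i\ka)=\tfrac14\|\eta'\|_2^2-\int\eta'\ti g\,dx+d^2.
\eeq
We claim that the right side is $O(q)$. First, $|\ti g|\le C\ka|W|\cosh\ze$ if $c_0\le1$, so
\[
\|\ti g\|_2\le C(q^{1/2}+c_0d).
\]
Second, multiply $\frac12\eta'-\ka\sinh\eta=f+g+\ti g$ by $\eta'$ and integrate. Since $f'\operatorname{arsinh}(f/\ka)$ has integral zero,
\[
\tfrac12\|\eta'\|_2^2=\int(g+\ti g)\eta'\,dx-\int f'\,\big(\eta+\operatorname{arsinh}(f/\ka)\big)dx.
\]
Here $|\eta+\operatorname{arsinh}(f/\ka)|\le|\sinh\eta+f/\ka|=\ka^{-1}|\frac12\eta'-g-\ti g|$. Consequently
\[
\|\eta'\|_2\le C(q^{1/2}+\|\ti g\|_2).
\]
Third, $y\mapsto\sqrt{1+y^2}-1$ is $1$-Lipschitz and at most $y^2/2$. Hence
$\ka(\cosh\ze-1)\le f^2/(2\ka)+|\frac12\eta'-g|$, and
\[
d\le C(q^{1/2}+\|\eta'\|_2).
\]
For small $c_0$ these three inequalities show that $d$, $\|\eta'\|_2$, and $\|\ti g\|_2$ are $O(q^{1/2})$, which proves the claim.

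Now \eqref{trace} and \eqref{defect} with $\ka=R$ give the second estimate of the lemma. The difference of the cases $\ka=2R$ and
$\ka=R$ gives
\[
\int_\R\frac{3R^2\la^2A(\la)\,d\la}{(R^2+\la^2)(4R^2+\la^2)}\le Cq,
\]
and this implies the first.
\end{proof}

From here to the end of Section~\ref{secapriori}, $v$ is a Schwartz solution and $T\ge1$. We fix a decomposition
$v(\cdot,0)=f+g+W'$ for which \eqref{normX} is at most $b$; note that $W\in H^1_\loc$. We also fix $R_1\ge2$ such that
$|W(x)-W(y)|\le c_0$ for $|x-y|\le1/R_1$. \emph{Constants depend only on $b$, $R_1$, and $T$.} Put $L=1000\,TR^2$ and
\begin{align*}
\epsilon(R)&=R^{-1/2}+\int_{-L}^L\Big(\frac{g^2}{R^2}+\frac{f'^2+f^4}{R^4}\Big)dx,\\
\delta(\ka)&=\ka^{-1/4}+\int_\R\Big(\frac{g^2}{\ka+|x|}+\frac{f'^2+f^4}{(\ka+|x|)^2}\Big)dx.
\end{align*}
Summing geometric series we see that
\beq\label{sum}
\sum_{j\ge0}\epsilon(2^jR)\le C\delta(R^2)\le C,\qquad R\ge1.
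\eeq

\begin{lemma}\label{leminit}
Let $R\ge R_1$, and let $\Psi_I$ be the transfer matrix of $v(\cdot,0)$ across $I=[0,L]$ or $I=[-L,0]$. Then
\beq\label{estinit}
\int_{R\le|\la|\le2R}\log\|\Psi_I\|\,d\la\le CR^2\epsilon(R),\qquad
\int_{|\la|\le2R}\log\|\Psi_I\|\,d\la\le CR^3.
\eeq
Moreover, for $t=0$ and $\ka=1$ we have $e^{|\ze(x)|}\le C(1+|x|)$ for all $x$.
\end{lemma}

\begin{proof}
Let $\chi(x)=\min(1,R\operatorname{dist}(x,\R\setminus I))$ and $W_0=W*\rho_{1/R}$. Put
\[
f_I=\chi f,\qquad g_I=1_I\big((1-\chi)f+g+W_0'\big).
\]
Let $W_I=W-W_0$ on $I$, continued linearly to zero over two intervals of length $R^{-2}$. Then $\|W_I\|_\infty\le c_0$.
The potential $f_I+g_I+W_I'$ equals $v(\cdot,0)$ on $I$, and its $L^1$ norm outside $I$ is at most $2c_0$. So for real $\la$ the norm
of its transfer matrix is comparable to $\|\Psi_I(\la)\|$.

Since $\|f\|_{L^4(I)}^2\le CR^2$, we have $\|f\|_{L^2(I)}^2\le CR^3$ and
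\[
\|(1-\chi)f\|_{L^2(I)}^2+R^{-2}\|\chi'f\|_2^2\le CR^{3/2}.
\]
Also $\|W_0'\|_2^2+R^2\|W_I\|_2^2\le CR^{3/2}$, because $W\in H^{1/4}$. Thus Lemma~\ref{lemtrace} applies with $q\le CR^2\epsilon(R)$
and gives \eqref{estinit}.

For the last claim let $\ell=(1+|x|)^{-1}$. By \eqref{normX}, the primitive $\ti w$ of $v(\cdot,0)$ which vanishes at $x$ is bounded
by $C$ on $[x,x+\ell]$. At $k=i$ the functions $y_1=e^{-\ti w}\psi_1$ and $y_2=-ie^{\ti w}\psi_2$ are positive, and
$y_1'=-e^{-2\ti w}y_2$, $y_2'=-e^{2\ti w}y_1$. In particular both decrease. Hence
\[
y_1(x)\le y_1(x+\ell)+C\ell y_2(x),\qquad \ell y_1(x+\ell)\le Cy_2(x).
\]
So $e^{\ze}=y_1/y_2\le C/\ell$ at $x$. Exchanging $y_1$ and $y_2$ bounds $e^{-\ze}$.
\end{proof}

\section{A priori estimates}\label{secapriori}

We have no control of the Weyl functions at later times yet, so we normalize them. Let
\[
D(P)=\diag\big(e^{-\ze(P,1)/2},e^{\ze(P,1)/2}\big),\qquad \hat\psi=D\psi,\qquad \hat M=DMD,
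\]
and form $\hat m_+$, $\hat\alpha$, $\hat s$ from $\hat\psi$. The quantity $E$ is unchanged. Now $\hat m_+(P,i)=i$, so \eqref{defM} gives
$\|\hat M(P,i)\|\le2$. Also $\hat s(P,i)=0$, so $1-|\hat s|^2\ge2/\Pi$ by the Schwarz lemma. The function
\[
h(P,k)=\log|\hat\alpha(P,k)|+\im\Theta(P,k)
\]
is harmonic in $\C_+$, and it is bounded and continuous in $\overline{\C_+}$. By \eqref{alg},
\beq\label{hE}
\big|h-\tfrac12\log E-\im\Theta\big|\le\log\Pi.
\eeq
The Toda map $Z_{P,P'}=D(P')\Phi(P',\cdot)\Phi(P,\cdot)^{-1}D(P)^{-1}$ from $\hat M(P)$ to $\hat M(P')$ has gain
$\gamma=|\hat\psi(P')|/|\hat\psi(P)|$. Thus
\beq\label{gain}
\big|\log\gamma+\im(\Theta(P')-\Theta(P))-h(P')+h(P)\big|\le1.
\eeq
Lemma~\ref{lemsplit} applies to these maps with an absolute constant.

Fix $P\in Q_T=[-T,T]^2$ and put
\[
H(k)=h(P,k)-h(O,k),\qquad \beta(R)=\int_\R\frac{|H(\la)|}{\la^2+R^2}\,d\la.
\]
As $H$ is the Poisson integral of its boundary values,
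\beq\label{poisson}
|H(k)|\le\frac{CR^2\beta(R)}{\im k},\qquad \int_{-6R}^{6R}|H(\la+iy)|\,d\la\le CR^2\beta(R)
\eeq
for $k\in\C_+$ with $|k|\le6R$ and for $0<y\le6R$. The following estimate is the core of the paper.

\begin{theorem}\label{thmbeta}
We have $\beta(\ka)\le C\delta(\ka)$ for all $\ka\ge1$ and $P\in Q_T$.
\end{theorem}

\begin{proof}
Let $R_0\ge R_1$ be a large power of two, depending only on $b,R_1,T$. We first show that if $R\ge R_0$ and
\beq\label{boot}
\beta(R)\le R^{3/2},
\eeq
then, with $C$ independent of $R_0$,
\beq\label{step}
\int_{R\le|\la|\le2R}|H|\,d\la\le CR^2\epsilon(R),\qquad \int_{|\la|\le2R}|H|\,d\la\le CR^3.
\eeq

Let $P_\pm=(\pm L,0)$. Consider $Z_+=Z_{P,P_+}$ and $Z_-=Z_{P_-,P}$, with gains $\gamma_\pm$ and with $F_\pm$, $\Gamma_\pm$ as in
Lemma~\ref{lemsplit}. Put $d_\pm(k)=\pm(h(O,k)-h(P_\pm,k))$. By \eqref{gain},
\beq\label{gainpm}
\log\gamma_\pm=-L\im k\pm\im\Theta(P,k)\mp H-d_\pm+O(1).
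\eeq
The monotonicity of $Ee^{2x\im k}$ and \eqref{hE} give $d_\pm\ge-2\log\Pi$. For $|k|\le6R$ we have
$|\im\Theta(P,k)|\le\frac L2|\im k|$. So \eqref{estF} yields
\beq\label{logF}
\log^+\|F_\pm(k)\|\le\Big(|H(k)|-\frac L2\im k\Big)^++3\log\Pi(k)+C
\eeq
for $k\in\C_+$, $|k|\le6R$. The left side is subharmonic in all of $\C$ and symmetric about the real axis.

Consider the rectangle $|\re k|\le4R$, $|\im k|\le y_0=R^{7/8}$. On its upper side, \eqref{poisson} and \eqref{boot} give
$|H|\le CR^{21/8}\le Ly_0/2$ if $R_0$ is large. Hence $\log^+\|F_\pm\|\le C\log R$ on both horizontal sides. On the vertical sides,
averaging \eqref{logF} over unit discs and using the second bound in \eqref{poisson} gives $\log^+\|F_\pm\|\le CR^4$. By the
maximum principle,
\[
\log^+\|F_\pm(k)\|\le C\log R+CR^4\,\frac{\cosh(\re k/y_0)\cos(\im k/y_0)}{\cosh(4R/y_0)}
\]
in the rectangle. For $|\re k|\le2R$ the right side is at most $C\log R$.

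Now use $\gamma_\pm\le2\|F_\pm\|+2\|\Gamma_\pm\|$. By \eqref{kolm} and Jensen's inequality,
\[
\int_{-2R}^{2R}\log^+\gamma_\pm(\la+i\eps)\,d\la\le CR\log R,\qquad 0<\eps\le1.
\]
Insert \eqref{gainpm} and let $\eps\to0$. We obtain
\[
\int_{-2R}^{2R}\big(\mp H(\la)-d_\pm(\la)\big)^+d\la\le CR\log R.
\]
On the real axis $d_\pm\le\log\|\Psi_I\|+C\log R$, where $I$ is the interval between $0$ and $\pm L$. Indeed, the last claim of
Lemma~\ref{leminit} gives $\|D(O)\|\le C$ and $\|D(P_\pm)\|\le CR$. Together with \eqref{estinit} this proves \eqref{step}.

Since $H$ is bounded, \eqref{boot} holds for all sufficiently large $R$. Suppose that it holds for $R,2R,4R,\dots$, where $R\ge R_0$.
Then \eqref{step} and \eqref{sum} give
\[
\beta(R/2)\le CR+C\sum_{j\ge0}\epsilon(2^jR)\le CR\le(R/2)^{3/2},
\]
provided $R_0$ is large. By descending induction, \eqref{boot} and \eqref{step} hold for all powers of two $R\ge R_0$.
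For $\ka\ge R_0^2$ choose such an $R$ with $R^2\le\ka<4R^2$. Then
\[
\beta(\ka)\le CR^3\ka^{-2}+C\delta(R^2)\le C\delta(\ka).
\]
For $1\le\ka\le R_0^2$ use $\beta(\ka)\le R_0^4\beta(R_0^2)$.
\end{proof}

\begin{corollary}\label{corapriori}
For $P\in Q_T$ we have
\begin{gather}\label{order}
\log\|Y(P,k)\|\le C(1+|k|)^3,\qquad k\in\C,\\ \label{type}
\big|\log\gamma_{Y(P,\cdot)}(k)+\im\Theta(P,k)\big|\le C+C\frac{|k|^2\delta(|k|)}{\im k},\qquad k\in\C_+,\ |k|\ge1.
\end{gather}
For $\ka\ge1$ we have $|G(P,\ka)|\le C\delta(\ka)$. For $|t|\le T$ and $0<\eps\le1$, with convolution in $x$,
\begin{gather}\label{fixedt}
\int_{-T}^T\cosh(2w)\,dx\le C,\qquad \int_{-T}^T(\cosh\ze-1)\,dx\le C\delta(\ka),\\ \label{smooth}
\iint_{Q_T}\big(\ze_x^2\cosh\ze+\ka^2(\cosh\ze-1)^2(\cosh\ze+2)\big)dx\,dt\le C\delta(\ka),\\ \label{sinh}
\|\sinh\ze\|_{L^3(Q_T)}\le C,\qquad \|\sinh\ze-\rho_\eps*\sinh\ze\|_{L^2(Q_T)}\le C\eps^{1/4},\\ \label{equi}
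\|v\|_{L^2(Q_T)}\le C,\qquad \|v-\rho_\eps*v\|_{L^2(Q_T)}\le C\big(\delta(\ka)^{1/2}+\ka\eps^{1/4}\big).
\end{gather}
\end{corollary}

\begin{proof}
Let $Z=Z_{O,P}$. By \eqref{estF} and \eqref{gain}, $\log\|Z\|\le|\im\Theta|+|H|+\log\Pi+C$ in $\C_+$. Averaging over unit discs
and using \eqref{poisson} gives $\log\|Z(k)\|\le C(1+|k|)^3$. In particular $Z(0)$ is bounded, as is $D(O)$. Since
\[
Y(P,k)=D(O)^{-1}Z(0)^{-1}Z(k)D(O),
\]
we obtain \eqref{order}, and \eqref{type} follows from \eqref{gain} and \eqref{poisson}. Cauchy's estimate now bounds $\xi^\pm(Y)$,
which gives the first part of \eqref{fixedt}.

By \eqref{hE}, $\ka|G|\le|H(i\ka)|+2\log\Pi(i\ka)$. Since $|H(i\ka)|\le\ka\beta(\ka)$, we get $|G|\le C\delta(\ka)$. The second part of
\eqref{fixedt} follows from $G_x=\cosh\ze-1$. As $T$ is arbitrary, the bound for $G$ also holds on a larger square.
Integrating \eqref{cons} against a cutoff in $x$ then gives \eqref{smooth}.

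By \eqref{smooth} and the Cauchy--Schwarz inequality, $\sinh\ze$ is locally bounded in $L^3$ and its $x$ derivative is locally
bounded in $L^1$. Interpolation gives \eqref{sinh}. Finally, \eqref{equi} follows from \eqref{zeta}, where we take $\ka=1$ for the first bound.
\end{proof}

\section{Proof of the main theorem}

Let $v_0\in X$, and let $v_n$ be Schwartz solutions with $v_n(\cdot,0)\to v_0$ in $X$. Choose decompositions whose three
components converge in the norms appearing in \eqref{normX}. Then $b$ and $R_1$ can be taken independent of $n$, and
\[
\delta_*(\ka)=\sup_n\delta_n(\ka)\to0\qquad\text{as }\ka\to\infty.
\]

By a \emph{chain at time $t$} we mean a family of Toda maps $Z_x$, $x\in\mathbb Q$, starting from $M[v_0]$, such that $Z_x$ has type
$(x,t)$ and $Z_x(0)=\mathbb I$. By Lemma~\ref{lemorder} the functions $x\mapsto\xi^\pm(Z_x)$ are nondecreasing, and any two chains
at time $t$ give the same one-sided limits. So if a chain exists, the Stieltjes measures $\mu_t^\pm$ of these functions
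depend only on $v_0$ and $t$.

\begin{lemma}\label{lemlimit}
A chain exists at every time $t$. The absolutely continuous parts of $\mu_t^\pm$ have the form $e^{\pm2w(x,t)}dx$, and
$w_n(\cdot,t_n)\to w(\cdot,t)$ in $L^2_\loc(\R)$ whenever $t_n\to t$.
\end{lemma}

\begin{proof}
It suffices to prove the convergence along a subsequence of any given subsequence. All functions with index $n$ are
evaluated at time $t_n$. By \eqref{order} and Montel's theorem we may assume that $Y_n((x,t_n),\cdot)$ converges locally uniformly for
every rational $x$. Since $M[v_n(\cdot,0)]\to M[v_0]$, the limits are Toda maps starting from $M[v_0]$, and the gains converge.
By \eqref{order} and \eqref{type} the limits form a chain. Hence $e^{\pm2w_n}dx\to\mu_t^\pm$ vaguely.

For $\ka\in\mathbb N$ write $w_n=\frac12\ze_n+r_n$, so that $r_n'=-\ka\sinh\ze_n$. By \eqref{fixedt},
$\|\ze_n\|_{L^2(-T,T)}^2\le C\delta_*(\ka)$, and for fixed $\ka$ the functions $r_n$ are bounded in $W^{1,1}(-T,T)$. So the sequence
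$w_n$ is relatively compact in $L^2_\loc$. We may assume that it converges to some $w$ in $L^2_\loc$ and almost everywhere. We may also
assume that $\cosh\ze_n\,dx\to\nu_\ka$ vaguely for every $\ka\in\mathbb N$.

Let $\varrho^\pm$ be the densities of the absolutely continuous parts of $\mu_t^\pm$. Fatou's lemma gives $\varrho^\pm\ge e^{\pm2w}$.
On an open interval $I$ the oscillation of $r_n$ is at most $\ka\int_I\cosh\ze_n$. Also
$(\int_Ie^{\ze_n}\int_Ie^{-\ze_n})^{1/2}\le\int_I\cosh\ze_n$. In the limit we get
\[
\big(\mu_t^+(I)\,\mu_t^-(I)\big)^{1/2}\le e^{\ka\nu_\ka(\bar I)}\,\nu_\ka(\bar I).
\]
Shrinking $I$ to a point shows that $(\varrho^+\varrho^-)^{1/2}\le d\nu_\ka/dx$ almost everywhere. By \eqref{fixedt},
\[
\int_{-T}^T\big((\varrho^+\varrho^-)^{1/2}-1\big)dx\le C\delta_*(\ka)\to0.
\]
The integrand is nonnegative. Thus $\varrho^+\varrho^-=1$, and therefore $\varrho^\pm=e^{\pm2w}$. In particular, $w$ depends only on $v_0$ and $t$.
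\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,{\rm(i)}]
Lemma~\ref{lemlimit} applies to every subsequence and every $t_n\to t$. So $w_n\to w$ in $C(\R,L^2_\loc)$, and
$v_n\to v:=w_x$ in $C(\R,H^{-1}_\loc)$. Consequently $\rho_\eps*v_n$ converges locally uniformly for each $\eps$. Choosing first $\ka$
large and then $\eps$ small in \eqref{equi}, we see that $v_n$ is a Cauchy sequence in $L^2(Q_T)$. By \eqref{defw},
$2v_n^3\to w_t+w_{xxx}$ as distributions, which gives the equation. The limit does not depend on the approximating sequence.
Since Schwartz functions are dense in $X$ and the target spaces are metrizable, a diagonal argument gives continuity in $v_0$.
\end{proof}

The next result takes the place of the time evolution of the scattering data.

\begin{theorem}\label{thmspec}
Let $v_0\in X$ and let $v$ be the solution just constructed. For almost every $t$ there is a Toda map $Z$ of type $(0,t)$ from
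$M[v_0]$ to $M[v(\cdot,t)]$ with $Z(0)$ diagonal. Conversely, let $t\in\R$ and let $u\in L^1_\loc(\R)$ be real. If there is such a map from
$M[v_0]$ to $M[u]$, then $u=v(\cdot,t)$.
\end{theorem}

\begin{proof}
Along a subsequence, $v_n(\cdot,t)\to v(\cdot,t)$ in $L^2_\loc$ for almost every $t$. For such $t$ the Weyl matrices converge, and so does
$w_n(0,t)$. By \eqref{order} and \eqref{type}, a limit point of $\Phi_n((0,t),\cdot)$ is the required map.

For the converse let $\Psi(x,k)$ be the transfer matrix of $u$ from $0$ to $x$. It has type $(x,0)$ by \eqref{alg} and \eqref{ric}. So
\[
Z_x(k)=\big(\Psi(x,0)Z(0)\big)^{-1}\Psi(x,k)Z(k)
\]
is a chain at time $t$. It solves \eqref{canon} with $w$ replaced by the primitive $\ti w(x)=\log|Z_{11}(0)|+\int_0^xu$. Hence
$\mu_t^+=e^{2\ti w}dx$, and Lemma~\ref{lemlimit} gives $\ti w=w(\cdot,t)$.
\end{proof}

For part (ii) we use Rybkin's argument \cite{Ry} for the evolution of Weyl solutions, as in \cite{LL}. Uniqueness by comparison of
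time transfer matrices along the Weyl directions also appears in \cite{Zh}.

\begin{proof}[Proof of Theorem~\ref{main}\,{\rm(ii)}]
Let $u$ be a bounded classical solution and consider \eqref{Lax} for $u$. For fixed $k$ the matrix in the time equation is bounded
on each strip. So a solution of \eqref{Lax} which is square integrable on a half line at $t=0$ remains so. Thus
$\Phi((0,t),\cdot)$ is a Toda map of finite order from $M[v_0]$ to $M[u(\cdot,t)]$, and it is diagonal at $k=0$.

It remains to find its type. By \eqref{ric},
\[
s(x)=e^{2ik}s(x+1)-\int_x^{x+1}e^{2ik(y-x)}u(y)\big(1-s(y)^2\big)dy.
\]
Since $|s|<1$, along a ray we get first $s=O(|k|^{-1})$ and then $s=u/(2ik)+O(|k|^{-2})$, locally uniformly in $(x,t)$. The time
equation now gives
\[
\alpha_t/\alpha=ikV_2+(V_1-2iku_x)s=4ik^3+O(1).
\]
By \eqref{alg} the type is $(0,t)$, and Theorem~\ref{thmspec} applies.
\end{proof}

Boundedness was used only to see that Weyl solutions stay Weyl solutions. For the solution constructed in \cite{ET} this is
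contained in \cite[Lemma~2.2]{ET}, because $\psi_1$ and $\psi_2$ solve the KdV Lax systems for $u^2+u_x$ and $u^2-u_x$ with spectral
parameter $k^2$. So that solution coincides with ours.

\begin{proof}[Proof of Theorem~\ref{main}\,{\rm(iii)} and Corollary~\ref{cor}]
Translations are bounded on $X$, so by density they commute with the solution map. Let $y_n\to\pm\infty$. Both $v_0$ and
$u_\pm(\cdot,0)$ lie in $\mathcal K$. By Lemma~\ref{lemX}, their translates by $y_n$ converge in $X$ along a subsequence, and by hypothesis
the two limits agree. By (i) and (ii), $v(\cdot+y_n,\cdot)$ and $u_\pm(\cdot+y_n,\cdot)$ have the same limit in
$C(\R,H^{-1}_\loc)\cap L^2_\loc(\R^2)$ along this subsequence. This proves \eqref{asym}.

Real quasi-periodic finite-gap solutions are bounded classical solutions. The function equal to $u_\pm(x,0)$ for $\pm x>0$ has
$\omega(h)=O(h^{1/2})$, so it lies in $\mathcal U$. The data in the corollary differ from it by an element of $L^p+H^s$, whose translates
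tend to zero as distributions. Hence (iii) applies.
\end{proof}

\section{Optimality of the weight}

We finally prove Theorem~\ref{sharp}. The wave packet has mass of order $N^2$ and speed of order $N^2$, and we show that
its passage leaves a trace in $G$. On the circle, a related discontinuity caused by mass at high frequencies was found by Molinet \cite{Mo}.

The data are bounded in $X$, with $f=W=0$. So Corollary~\ref{corapriori} holds for $v=v_N$ uniformly in $N$, with $\delta\le C$.
Fix $0\le\chi\in C_c^\infty(-1,1)$ with integral one. Below, $c$ and $C$ are positive and independent of $N$ and $\ka$.

\begin{lemma}\label{lemflux}
For $1\le t\le2$ and $\ka\ge1$,
\[
\liminf_{N\to\infty}\int\chi(x)\big(G_N((x,t),\ka)-G_N((x,0),\ka)\big)dx\ge c-C/\ka.
\]
\end{lemma}

\begin{proof}
With $\mathcal E=v_x^2+v^4$, direct computation gives the classical identities
\beq\label{laws}
(\pa_t+\pa_x^3)v^2=3\mathcal E_x,\qquad (\pa_t+\pa_x^3)\mathcal E=\big(3v_{xx}^2+24v^2v_x^2+4v^6\big)_x.
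\eeq
The first three conserved quantities are
\begin{gather*}
m_N=\int v^2dx=\big(\tfrac12+o(1)\big)\|\vartheta\|_2^2N^2,\qquad \int\mathcal E\,dx=(1+o(1))N^2m_N,\\
\int\big(v_{xx}^2+10v^2v_x^2+2v^6\big)dx=O(N^6).
\end{gather*}
From \eqref{laws},
\[
\frac d{dt}\int xv^2dx=-3\int\mathcal E\,dx,\qquad \frac d{dt}\int x^2v^2dx=6\int xv\,(v_{xx}-v^3)\,dx.
\]
So at time $t\in[1,2]$ and for large $N$ we have $\int xv^2\le-N^2m_N/2$ and $\|xv\|_2\le CN^3$. The Cauchy--Schwarz inequality gives
$\int_{x<-1}v^2\ge cN^2$.

Integrate \eqref{laws} against primitives of cutoff functions and use \eqref{equi}. With double integrals taken over
$(-1,1)\times(0,t)$, we obtain for large $N$
\[
\iint\chi\,\mathcal E\ge cN^2,\qquad \iint(v_{xx}^2+v^6)\le CN^4.
\]
Integration by parts and \eqref{zeta} turn the first inequality into
\[
\iint\chi\,\big(\tfrac12\ze_x-\ka\sinh\ze\big)(v^3-v_{xx})\ge cN^2-C.
\]
For fixed $\ka$ the terms containing $\sinh\ze$ are $o(N^2)$. Indeed, interpolation between $L^2$ and $L^6$ gives
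$\|v^3\|_{L^{3/2}}\le CN^{5/3}$, which we pair with the first bound in \eqref{sinh}. The second bound in \eqref{sinh} and two
integrations by parts give $|\iint\chi v_{xx}\sinh\ze|\le C(\eps^{1/4}N^2+\eps^{-2})$, and we take $\eps=N^{-1/2}$. It follows that
$\liminf_N\iint\chi\ze_x^2\ge c$.

Now integrate \eqref{cons} against $\chi$. The term $G_{xxx}$ contributes $\iint\chi''(\cosh\ze-1)$, which is $O(1/\ka)$ by \eqref{smooth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}]
By \eqref{equi} and Fatou's lemma, applied to a weighted sum of local norms, for almost every $t\in(1,2)$ some subsequence of
$v_N(\cdot,t)$ is bounded in $L^2_\loc(\R)$. Fix such a $t$ and such a subsequence, and suppose that $v_N(\cdot,t)\to u(\cdot,t)$ as distributions.
Then the primitives vanishing at $0$ converge locally uniformly. So the Weyl matrices and the spatial transfer matrices converge to
those of $u$, at time $t$ as well as at time $0$.

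By \eqref{fixedt}, $w_N(\cdot,t)$ is bounded in $H^1_\loc$. By \eqref{order} we may therefore assume that $\Phi_N((0,t),\cdot)$ converges.
Write the limit as $\Phi_u((0,t),\cdot)Z$, where the index $u$ refers to the solution $u$. Then $Z$ is a Toda map from $M[\varphi]$ to
itself, so $e_+$ and $e_-$ are eigenvectors of $Z(k)$ for $k\in\C_+$.

Since $\varphi$ vanishes for $x\le0$, we have $e_-=(1,-i)^T$. By analyticity this is an eigenvector for all $k$, and since $Z$ is real on
$\R$, so is $(1,i)^T$. Moreover $m_+\not\equiv i$. Otherwise $s$ would vanish at $x=0$, so that $|a|=1$ on $\R$, and \eqref{trace} and
\eqref{zeta} would give $\varphi=0$. Thus $Z(k)$ has three distinct eigendirections for $k$ in an open set, and $Z=\pm\mathbb I$.

Consequently $G_N\to G_u$ locally uniformly in $x$, at times $0$ and $t$, for every $\ka$. But $G_u\to0$ on $Q_2$ uniformly as
$\ka\to\infty$, by Corollary~\ref{corapriori}. This contradicts Lemma~\ref{lemflux}.
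\end{proof}

\end{document}
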